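\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\C{\mathbb{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\eps{\varepsilon}
\newcommand\id{\mathrm{id}}
\newcommand\HK{\operatorname{HK}}
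\newcommand\GI{\operatorname{GI}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[A short proof of the inverse theorem]{A short proof of the inverse theorem for the Gowers $U^{s+1}[N]$-norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Green, Tao and Ziegler that a bounded function on $[N]$ with large $U^{s+1}[N]$-norm correlates with an $s$-step nilsequence of bounded complexity. The proof is an induction on $s$ in an ultraproduct of cyclic groups, and builds the nilmanifold one central extension at a time. It uses no sumset theory, no bracket polynomials, no equidistribution theorem for polynomial orbits, and no structure theorem for nilspaces or ergodic systems.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a new proof of the inverse theorem for the Gowers norms, which was conjectured by Green and Tao \cite{gt-primes} under the name $\GI(s)$ and proved by Green, Tao and Ziegler \cite{gtz}.

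We start with the definitions. Let $\cC$ denote complex conjugation. For a complex-valued function $f$ on an abelian group $Z$, and for $x \in Z$ and $h \in Z^d$, put
\[ \partial^d f(x;h) := \prod_{\omega \in \{0,1\}^d} \cC^{|\omega|} f(x+\omega\cdot h). \]
When $Z$ is finite, the \emph{Gowers norm} of $f$ is $\|f\|_{U^d} := (\E_{x,h}\,\partial^d f(x;h))^{1/2^d}$. A function $f$ on $[N] := \{1,\dots,N\}$ is extended by zero to $\Z/\tilde N\Z$, where $\tilde N \geq 2^dN$, and one sets $\|f\|_{U^d[N]} := \|f\|_{U^d}/\|1_{[N]}\|_{U^d}$. This ratio does not depend on $\tilde N$.

An \emph{$s$-step nilmanifold} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group of step at most $s$ by a lattice, that is, by a discrete cocompact subgroup.

\begin{theorem}[$\GI(s)$]\label{main}
Let $s \geq 1$ and $0<\delta\leq 1$. There are constants $C,c>0$ and a finite list of $s$-step nilmanifolds, each carrying a smooth Riemannian metric, for which the following holds. If $N \geq 1$ and $f\colon [N]\to\C$ satisfies $|f|\leq 1$ and $\|f\|_{U^{s+1}[N]}\geq\delta$, then
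\[ \big|\E_{n\in[N]} f(n)\overline{F(g^nx)}\big| \geq c \]
for some $G/\Gamma$ on the list, some $g\in G$ and $x\in G/\Gamma$, and some $F\colon G/\Gamma\to\C$ with $|F|\leq 1$ and Lipschitz constant at most $C$.
\end{theorem}

The existing proofs are as follows.
\begin{enumerate}
\item The case $s=1$ is Fourier analysis. The case $s=2$ is in \cite{gt-u3} and the case $s=3$ is in \cite{gtz-u4}. Both build on the work of Gowers \cite{gowers}.
\item The proof in \cite{gtz} studies how the nilsequences correlating with the derivatives of $f$ depend on the direction of differentiation. It needs Freiman-type theorems, the quantitative equidistribution theory of \cite{gt-orbits}, a second induction on degree and rank, and a symmetry argument. Leng, Sah and Sawhney \cite{lss} developed this approach to obtain quasipolynomial bounds.
\item Manners \cite{manners} gave a different quantitative proof, based on a structure theory for approximate polynomials.
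\item Szegedy \cite{sz-hofa} and Candela and Szegedy \cite{cs-inverse} gave proofs through the theory of nilspaces \cite{acs,candela,gmv}, which grew out of the ergodic work of Host and Kra \cite{hk}. The same foundations have recently given an inverse theorem with nilmanifolds on all finite abelian groups \cite{cgs-jt}.
\end{enumerate}

The proof below is closest to those in the last item, and \S\ref{strategy} says what it borrows from them. It does not quote their theorems. Apart from textbook analysis and Lie theory, it assumes three things: elementary facts about filtered nilpotent groups (\S\ref{notation}), the basic properties of Loeb measure (\S\ref{ultra}), and the fact that a central extension of a Lie group by a torus is a Lie group (Theorem \ref{gleason}). Like the proof in \cite{gtz}, it gives no explicit values for $C$ and $c$.

\section{Strategy of the proof}\label{strategy}

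It is useful to recall first how the argument of Candela and Szegedy goes. An ultraproduct of cyclic groups gives rise to a cubic coupling, whose characteristic factor is a compact nilspace by the main theorem of \cite{cs-couplings}. This nilspace is an inverse limit of nilspaces of finite rank. A stability theorem turns the measurable map to one of these into a true morphism. The nilspace is then shown to be toral, and toral nilspaces are nilmanifolds.

We instead keep an actual nilmanifold and an actual polynomial orbit at every stage of the induction. Let $Z$ be an ultraproduct of groups of prime order. Suppose that the $U^s$-norm on $Z$ is controlled by a $\sigma$-algebra $\cN$ which can be approximated by well-distributed polynomial orbits of degree $s-1$. We pass to degree $s$ in four steps.

\begin{enumerate}
\item (Characters) A function with nonzero $U^{s+1}$-norm correlates with a function all of whose derivatives are $\cN$-measurable. The latter is an eigenvector of a compact operator (\S\ref{find}). After normalisation such functions form a group, which is torsion-free modulo $\cN$ (\S\ref{torsion-sec}).
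\item (Correction) If $\phi$ is such a character, then $\partial^{s+1}\phi$ is nearly a function on the cubes of one nilmanifold $G/\Gamma$ of degree $s-1$. A small change to $\phi$ makes this exact (\S\ref{correct-sec}).
\item (Central extension) The same correction lemma shows that a small translation by $G$ changes $\partial^{s+1}\phi$ by a coboundary. This gives a central extension of $G$. The character agrees with a function on the resulting nilmanifold up to an ordinary polynomial phase, which we absorb into the orbit (\S\ref{build}).
\item (Equidistribution) Orthogonality of characters shows that the new orbit is again well distributed (\S\ref{equi}).
\end{enumerate}

Most of the individual ideas have earlier sources. Higher order characters on ultraproducts, their construction from an algebra of kernels, and their orthogonality on cubes are due to Szegedy \cite{sz-alg,sz-hofa}; see \cite{cgs-spectral} for a finitary version. Torsion-freeness has a counterpart for nilcharacters in \cite[Appendix E]{gtz}. Building a nilpotent group by lifting small translations is the method of Host and Kra \cite{hk} and Ziegler \cite{ziegler}. We use it in the cubical form of Antol\'{\i}n Camarena and Szegedy \cite{acs}, who also push cocycles down to factors of finite rank by averaging. The fact that a cocycle which is small on average is a coboundary appears in \cite[\S4]{cs-inverse}.

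The contribution here is an inductive hypothesis that lets these ideas work without the surrounding theory. Its main part is a conditional independence property, which we call regularity (Definition \ref{good}). Regularity is easy to carry from one degree to the next, and it allows every averaging argument to take place on the abelian group $Z$. One lemma, Proposition \ref{correct}, then gives both finite-dimensionality and the lifting of translations. The only stability theorem needed is the one for polynomial phases.

\section{Basic notation}\label{notation}

We write $\T$ for the unit circle in $\C$, and $e(t):=e^{2\pi it}$. Operations on $\T^r$ are coordinatewise, and $z^\xi:=\prod_i z_i^{\xi_i}$ for $z \in \T^r$ and $\xi\in\Z^r$. We put $\sgn z:=z/|z|$ and $\sgn 0:=1$, so that
\begin{equation}\label{sgn}
|w-\sgn z|\leq 2|w-z| \qquad (w\in\T,\ z\in\C).
\end{equation}
For a function on an abelian group, $T^hf:=f(\cdot+h)$ and $\Delta_hf:=T^hf\cdot\overline f$.

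We identify $\{0,1\}^m$ with the set of subsets of $[m]$. The \emph{cube} $(x;h)$ has \emph{root} $x$ and \emph{vertices} $x+\omega\cdot h$. For any map $\pi$ we write $\pi[x;h]:=(\pi(x+\omega\cdot h))_\omega$. A \emph{face} of $\{0,1\}^m$ of codimension $i$ is obtained by fixing $i$ coordinates. If $E$ is a face and $a$ is a group element, $a^E$ denotes the tuple equal to $a$ on $E$ and to the identity elsewhere.

Let $G$ be a connected, simply connected nilpotent Lie group. A \emph{filtration of degree $\leq s$} is a chain of closed connected subgroups $G=G_0=G_1\supseteq G_2\supseteq\cdots$ with $[G_i,G_l]\subseteq G_{i+l}$ and $G_{s+1}=\{\id\}$. We call $X=G/\Gamma$ a \emph{filtered nilmanifold} if $\Gamma\cap G_i$ is a lattice in $G_i$ for every $i$. For $k\geq0$, let $P^k=P^k(G)$ be the set of maps $\R\to G$ of the form
\[ t\mapsto\exp\Big(\sum_{i\geq0}t^iY_i\Big),\qquad Y_i\in\log G_{i+k}. \]
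The elements of $P^0$ are the \emph{polynomial sequences}. The \emph{cube group} $\HK^m(G)\leq G^{\{0,1\}^m}$ is generated by the $a^E$ with $E$ of codimension $i$ and $a\in G_i$, for $0 \leq i \leq m$.

We use the following standard facts. For the first three see \cite[\S6]{gt-orbits} and \cite[Chapters 12 and 14]{hk-book}; the last follows from \cite{malcev}.

\begin{itemize}
\item[(N1)] Under pointwise multiplication $P^k$ is a connected, simply connected nilpotent Lie group. If $g\in P^k$ and $h \in \R$, then $g^{-1}g(\cdot+h)\in P^{k+1}$. The subgroup $P^k(\Gamma):=\{g\in P^k: g(\Z)\subseteq\Gamma\}$ is a lattice.
\item[(N2)] Put $E_\alpha:=\{\omega:\omega\supseteq\alpha\}$. Each element of $\HK^m(G)$ is uniquely a product $\prod_{\alpha\subseteq[m]}a_\alpha^{E_\alpha}$, in lexicographic order, with $a_\alpha\in G_{|\alpha|}$. If its entries lie in a subgroup of $G$, then so do the $a_\alpha$. The image $\HK^m(X)$ of $\HK^m(G)$ in $X^{\{0,1\}^m}$ is compact, and carries a unique $\HK^m(G)$-invariant probability measure $\mu_m$.
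\item[(N3)] If $g\in P^0$, $x\in\Z$ and $h\in\Z^m$, then $g[x;h]\in\HK^m(G)$.
\item[(N4)] Up to isomorphism there are only countably many nilmanifolds.
\end{itemize}

We also use one classical result on topological groups; see \cite{gleason} or \cite[\S2.6]{tao}.

\begin{theorem}\label{gleason}
Let $H$ be a Hausdorff topological group with a central subgroup isomorphic to $\T^r$. If $H/\T^r$ is a Lie group, then so is $H$.
\end{theorem}

\section{Working in an ultraproduct}\label{ultra}

Fix primes $p_j\to\infty$ and a non-principal ultrafilter on the set of indices $j$. The symbol $\lim_j$ and the phrase ``for most $j$'' refer to this ultrafilter. Let $Z$ be the ultraproduct of the fields $\Z/p_j\Z$. It is a field of characteristic zero, and we write its elements as $x=(x_j)$.

Each power $Z^m$ carries a complete probability measure, the \emph{Loeb measure}, whose integral we denote by $\E$. It has the following properties (see \cite{es} or \cite[\S2.10]{tao}).

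\begin{itemize}
\item[(L1)] Given maps $W_j$ from $(\Z/p_j\Z)^m$ to a compact metric space $Y$, the map $W(x):=\lim_jW_j(x_j)$ is measurable. If $Y\subseteq\C$, then $\E W=\lim_j\E W_j$, and every measurable map $Z^m \to Y$ agrees almost everywhere with such a limit.
\item[(L2)] Surjective affine maps $Z^m\to Z^{m'}$ preserve the measure.
\item[(L3)] (Fubini) If $W$ is bounded and measurable on $Z^{m+m'}$, then $W(x,\cdot)$ is measurable for almost every $x$, the function $\E_yW(x,y)$ is measurable, and $\E W=\E_x\E_yW(x,y)$.
\end{itemize}

All functions on $Z^m$ will be measurable, identities between them hold almost everywhere, and all $\sigma$-algebras contain the null sets. We put $\dist(W,\cD):=\|W-\E(W|\cD)\|_1$. This is at most twice the $L^1$ distance from $W$ to any $\cD$-measurable function.

Two consequences of (L3) will be used often. A function invariant under every translation is constant. Also, if $W$ is bounded and $W(\cdot,y)$ is $\cD$-measurable for almost every $y$, then $\E_yW(\cdot,y)$ is $\cD$-measurable, because it is orthogonal to $L^2(\cD)^\perp$.

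The Gowers norms of a bounded function $f$ on $Z$ are defined by the same formula as before, although they are now only seminorms. Let $\alpha\in\{0,1\}^d$. Suppose that for each $i$ we have a function $W_i(x;h)$, bounded by $1$, which depends only on the face $\{\omega_i\neq\alpha_i\}$ of the cube $(x;h)$. Then
\begin{equation}\label{cs}
\Big|\E_{x,h}\,f(x+\alpha\cdot h)\prod_{i=1}^dW_i(x;h)\Big|\leq\|f\|_{U^d}.
\end{equation}
Indeed, by reflecting the cube we may take $\alpha=(1,\dots,1)$. Then $W_i$ does not depend on $h_i$, and the usual $d$ applications of the Cauchy--Schwarz inequality remove $W_1,\dots,W_d$ in turn.

\begin{lemma}[Dichotomy]\label{dich}
Let $\cD$ be a translation-invariant $\sigma$-algebra on $Z^m$. Let $W\colon Z^m\to\T$ be such that $\Delta_aW$ is $\cD$-measurable for every $a \in Z^m$. Then either $W$ is $\cD$-measurable or $\E(W|\cD)=0$.
\end{lemma}

\begin{proof}
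Put $W':=\E(W|\cD)$. Then $T^aW'=\E(T^aW|\cD)=(\Delta_aW)W'$. So $W'\overline W$ is translation-invariant, and hence constant.
\end{proof}

For $y\in Z$ put $\mathbf e(y):=\lim_je(y_j/p_j)$. The next lemma is proved in Appendix \ref{phase-app}.

\begin{lemma}[Polynomial phases]\label{phase}
Let $d\geq0$, and let $\phi\colon Z\to\T$ satisfy $\partial^{d+1}\phi=1$. Then $\phi=\kappa\,\mathbf e(Q)$ for some $\kappa\in\T$ and some $Q\in Z[x]$ of degree at most $d$. If moreover $\|\phi-1\|_1<1$, then $\phi$ is constant.
\end{lemma}

\section{Characters and nilfactors}\label{defs}

Let $\cB$ be a $\sigma$-algebra on $Z$, and let $I\subseteq[m]$. We need two $\sigma$-algebras on the space $Z^{1+m}$ of cubes $(x;h)$:
\begin{itemize}
\item $\cB^I$ is generated by the functions $b(x+\omega\cdot h)$, where $\omega\subseteq I$ and $b$ is $\cB$-measurable;
\item $\cA_I$ is generated by all measurable functions of $(x;h_I)$, where $h_I:=(h_i)_{i\in I}$.
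\end{itemize}

\begin{definition}[Characters]
Let $\cN_0$ be the trivial $\sigma$-algebra on $Z$. For $s\geq1$, a \emph{character of order $s$} is a function $\phi\colon Z\to\T$ such that $\Delta_h\phi$ is $\cN_{s-1}$-measurable for every $h \in Z$, and $\partial^{s+1}\phi$ is $\cN_{s-1}^{[s+1]}$-measurable. Let $\cN_s$ be the $\sigma$-algebra generated by these characters.
\end{definition}

By induction, the characters of order $s$ form a translation-invariant group which contains every $\cN_{s-1}$-measurable function $Z\to\T$. So $\cN_s$ is translation-invariant and contains $\cN_{s-1}$, and the characters span a dense subspace of $L^2(\cN_s)$.

\begin{definition}[Nilfactors]\label{good}
A \emph{nilfactor of degree $\leq s$} consists of a filtered nilmanifold $X=G/\Gamma$ of degree $\leq s$ and a map
\[ \pi\colon Z\to X,\qquad\pi(x)=\lim_jg_j(x_j)\Gamma, \]
where $g_j\in P^0(G)$ and $g_j(n+p_j)\Gamma=g_j(n)\Gamma$ for all $n \in \Z$. We refer to it by the $\sigma$-algebra $\cB$ that $\pi$ generates. It is \emph{good} if it has the following two properties for every $m \geq 0$.
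\begin{itemize}
\item (Balance) The distribution of $\pi[x;h]$ on $\HK^m(X)$ is $\mu_m$.
\item (Regularity) If $I,J\subseteq[m]$ and $W$ is bounded and $\cB^{[m]}$-measurable, then $\E(W|\cA_I\vee\cA_J)$ is $\cB^I\vee\cB^J$-measurable.
\end{itemize}
\end{definition}

Note that $\pi[x;h]$ always lies in $\HK^m(X)$, by (N2) and (N3). The case $I=J$ of regularity says that averaging $W$ over some of the $h_i$ gives a function of the values of $\pi$ on the remaining face.

\begin{example}
The one-point nilmanifold gives a good nilfactor of degree $0$. For nonzero $a \in Z$, the map $\pi(x)=\mathbf e(ax)$ gives a good nilfactor of degree $1$. In this case $\cB^I$ is generated by the independent uniform variables $\mathbf e(ax)$ and $\mathbf e(ah_i)$, $i\in I$.
\end{example}

Here is the statement that we prove by induction.

\begin{theorem}[Structure theorem]\label{structure}
Let $s\geq0$.
\begin{itemize}
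\item[(a)] If $f\colon Z \to \C$ is bounded and $\|f\|_{U^{s+1}}>0$, then $\E(f|\cN_s)\neq0$.
\item[(b)] Given $\eps>0$ and finitely many bounded $\cN_s$-measurable functions $f_i$, there is a good nilfactor $\cB\subseteq\cN_s$ of degree $\leq s$ with $\dist(f_i,\cB)\leq\eps$ for all $i$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{structure}]
Using (N4), enumerate the $s$-step nilmanifolds, and give each a smooth Riemannian metric. Suppose that Theorem \ref{main} fails for some $\delta$. Then for every $j$ there is $f_j\colon[N_j]\to\C$, with $|f_j|\leq1$ and $\|f_j\|_{U^{s+1}[N_j]}\geq\delta$, for which the conclusion fails with $C=j$, $c=1/j$ and the first $j$ nilmanifolds. Since $\|f_j\|_\infty\geq\delta$, Fourier inversion shows that $f_j$ has correlation at least $\delta/N_j$ with a linear phase. Hence $N_j\to\infty$.

Choose primes $p_j$ between $2^{s+1}N_j$ and $2^{s+2}N_j$, extend $f_j$ by zero to $\Z/p_j\Z$, and let $f$ be the limit of the $f_j$. The Gowers norms of $1_{[N_j]}$ are at least its mean, so $\|f\|_{U^{s+1}}\geq2^{-s-2}\delta$. By Theorem \ref{structure} there is a nilfactor $\pi\colon Z\to X$ of degree $\leq s$ such that $\E f\,\overline{F\circ\pi}\neq0$ for some Borel function $F$ with $|F| \leq 1$. By approximation we may take $F$ continuous. By (L1) there is $c>0$ such that, for most $j$,
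\[ \big|\E_{n\in[N_j]}f_j(n)\overline{F(g_j(n)\Gamma)}\big|\geq2c. \]
By Proposition \ref{lift}, $F(g_j(n)\Gamma)$ is uniformly within $c$ of $F'(a_j^ny_j)$, where $F'$ is a fixed Lipschitz function, bounded by $1$, on a fixed $s$-step nilmanifold. For large $j$ this contradicts the choice of $f_j$.
\end{proof}

\section{The induction in outline}\label{outline}

We now reduce Theorem \ref{structure} to four propositions. The case $s=0$ is trivial, since $\|f\|_{U^1}=|\E f|$. From here to the end of \S\ref{equi} we fix $s\geq1$ and assume the theorem for $s-1$. We write $\cN:=\cN_{s-1}$, and ``character'' means character of order $s$. In particular, for bounded $f$,
\begin{equation}\label{ind}
\E(f|\cN)=0\quad\Longrightarrow\quad\|f\|_{U^s}=0.
\end{equation}

\begin{proposition}[Existence of characters]\label{exist}
If $f$ is bounded and $\|f\|_{U^{s+1}}>0$, then $\langle f,a\phi\rangle\neq0$ for some $a\in L^\infty(\cN)$ and some character $\phi$.
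\end{proposition}

\begin{proposition}[No torsion]\label{torsion}
If $\phi$ is a character and $\phi^q$ is $\cN$-measurable for some integer $q\geq1$, then $\phi$ is $\cN$-measurable.
\end{proposition}

For $h\in Z^d$ and $k \in Z$, let $h^{i\to k}$ be the result of replacing $h_i$ by $k$. A \emph{$d$-cocycle} is a function $\sigma\colon Z^{1+d}\to\T$ such that, for each direction $i\in[d]$,
\begin{equation}\label{cocycle}
\sigma(x;h)=\sigma(x;h^{i\to k})\,\sigma(x+k;h^{i\to h_i-k})
\end{equation}
for almost every $(x,h,k)$. For any $u\colon Z\to\T$, the function $\partial^du$ is a cocycle. If $d\geq1$, a constant cocycle equals $1$.

Call a $\sigma$-algebra $\cD$ on $Z$ \emph{closed} if $\E_hW(x;h)$ is $\cD$-measurable for every $m$ and every bounded $\cD^{[m]}$-measurable $W$. Good nilfactors are closed, by regularity with $I=J=\emptyset$. So is $\cN$, because part (b) for $s-1$ lets us approximate any bounded $\cN^{[m]}$-measurable function in $L^1$ by a $\cB^{[m]}$-measurable one, with $\cB\subseteq\cN$ good.

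\begin{proposition}[Correction]\label{correct}
Let $d\geq1$, and let $\eps>0$ be sufficiently small in terms of $d$. Let $\cB$ be a good nilfactor, and let $\cD\supseteq\cB$ be closed. Let $\sigma$ be a $\cD^{[d]}$-measurable $d$-cocycle with $\dist(\sigma,\cB^{[d]})\leq\eps$. Then there is a $\cD$-measurable $u\colon Z\to\T$, with $\|u-1\|_1=O_d(\sqrt\eps)$, such that $\sigma\,\overline{\partial^du}$ is $\cB^{[d]}$-measurable. In particular, if $\cB$ is trivial then $\sigma=\partial^du$.
\end{proposition}

A tuple $\phi=(\phi_1,\dots,\phi_r)$ of characters is \emph{independent} if $\phi^\xi$ is not $\cN$-measurable for any nonzero $\xi\in\Z^r$.

\begin{proposition}[Extension]\label{extend}
Let $\cB\subseteq\cN$ be a good nilfactor of degree $\leq s-1$. Let $\phi$ be an independent tuple of characters such that $\partial^{s+1}\phi$ is $\cB^{[s+1]}$-measurable. Then $\cB$ and $\phi$ together generate a good nilfactor of degree $\leq s$.
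\end{proposition}

\begin{proof}[Proof of Theorem \ref{structure} assuming these propositions]
Part (a) follows from Proposition \ref{exist}. In part (b) we may suppose that the $f_i$ are characters. Modulo the $\cN$-measurable characters they generate a finitely generated abelian group, which is free by Proposition \ref{torsion}. So there is an independent tuple $\phi=(\phi_1,\dots,\phi_r)$ with $f_i=a_i\phi^{\xi_i}$, where $a_i \colon Z \to \T$ is $\cN$-measurable and $\xi_i\in\Z^r$.

Let $\eta>0$ be small. Part (b) for $s-1$ gives a good nilfactor $\cB\subseteq\cN$ of degree $\leq s-1$ with
\[ \dist(a_i,\cB)\leq\eta\quad\text{and}\quad\dist(\partial^{s+1}\phi_l,\cB^{[s+1]})\leq\eta \]
for all $i$ and $l$. If $r=0$ we are done. Otherwise, apply Proposition \ref{correct} to each $\partial^{s+1}\phi_l$ with $\cD=\cN$, obtaining functions $u_l$. The characters $\phi_l':=\phi_l\overline{u_l}$ are still independent, and they satisfy the hypothesis of Proposition \ref{extend}. Together with $\cB$ they therefore generate a good nilfactor $\tilde\cB\subseteq\cN_s$. We have $\dist(f_i,\tilde\cB)=O(\sqrt\eta)$, with a constant depending only on $s$ and $\xi_i$. It remains to take $\eta$ small enough.
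\end{proof}

\section{Finding a character}\label{find}

In this section we prove Proposition \ref{exist}. For bounded functions $f_\omega$, indexed by $\omega\subseteq[s+1]$, consider the Gowers inner product
\[ \langle(f_\omega)\rangle:=\E_{x,h}\prod_\omega\cC^{|\omega|}f_\omega(x+\omega\cdot h). \]
By \eqref{cs} it vanishes if some $f_\omega$ has $U^{s+1}$-norm zero. Fix a direction $i$, and write $t$ for $h_i$. Then
\begin{equation}\label{edge}
\langle(f_\omega)\rangle=\E_{t,x}\,f_\emptyset(x)\overline{f_{\{i\}}(x+t)}\,D_t(x),
\end{equation}
where
\[ D_t(x):=\E_{(h_l)_{l\neq i}}\prod_{\omega\neq\emptyset,\ i\notin\omega}\cC^{|\omega|}\big(f_\omega\overline{T^tf_{\omega\cup\{i\}}}\big)(x+\omega\cdot h). \]
By \eqref{cs} and \eqref{ind}, $D_t$ is orthogonal to $D_t-\E(D_t|\cN)$. So $D_t$ is $\cN$-measurable.

\medskip
\textsc{An algebra of operators.}
Let $\cK$ be the space of bounded kernels $K\colon Z^2\to\C$ such that $x\mapsto K(x+t,x)$ is $\cN$-measurable for almost every $t$. A kernel acts on $L^2(Z)$ by $K\psi(y):=\E_xK(y,x)\psi(x)$. This operator is compact, since Bessel's inequality gives $\sum_l\|K\psi_l\|_2^2\leq\|K\|_\infty^2$ for any finite orthonormal family $(\psi_l)$.

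The space $\cK$ is closed under limits in $L^\infty$ and under adjoints. It is closed under composition, because
\[ (KK')(x+t,x)=\E_kK(x+t,x+k)K'(x+k,x) \]
is an average of $\cN$-measurable functions of $x$. It is also closed under composition with the operators $aT^h$, where $a\in L^\infty(\cN)$ and $h\in Z$. Its closure $\cR$ in the operator norm is therefore a $*$-algebra, stable under multiplication by the $aT^h$.

Take $i=1$ and all $f_\omega$ equal to $f$, and put $K(x+t,x):=D_t(x)$. Then $K\in\cK$ and $K(y,x)=\overline{K(x,y)}$. By \eqref{edge}, $\langle K\psi,\psi'\rangle$ is the Gowers inner product with $\psi$ at $\emptyset$, $\psi'$ at $\{1\}$ and $f$ elsewhere. In particular $\langle Kf,f\rangle>0$. So $K$ has an eigenspace $V$, with eigenvalue $\lambda\neq0$, which is not orthogonal to $f$. This space is finite-dimensional and consists of bounded functions. Every nonzero $\psi\in V$ has $\langle K\psi,\psi\rangle\neq0$, and hence
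\begin{equation}\label{positive}
\|\psi\|_{U^{s+1}}>0.
\end{equation}

By the spectral theorem, the orthogonal projection onto $V$ lies in $\cR$. Among the orthogonal projections $P\in\cR$ with range in $V$ and $Pf\neq0$, choose one of least rank. Then
\begin{equation}\label{scalar}
PaT^hP\in\C P\qquad\text{for all }a\in L^\infty(\cN),\ h\in Z.
\end{equation}
For otherwise the real or imaginary part of this operator, restricted to the range of $P$, would have a nontrivial spectral projection $P'\in\cR$. One of $P'$ and $P-P'$ would then contradict the choice of $P$.

\medskip
\textsc{The projection has rank one.}
Suppose that $f_\emptyset$ and $f_{\{i\}}$ lie in the range of $P$. By \eqref{edge} and \eqref{scalar}, $\langle(f_\omega)\rangle$ equals $\langle f_\emptyset,f_{\{i\}}\rangle$ times a quantity depending only on the other $f_\omega$.

Now suppose that this range contains orthonormal vectors $\psi,\psi'$, and start with $\psi$ at every vertex. By the case $i=1$, the Gowers inner product is unchanged if we put $\psi'$ at both $\emptyset$ and $\{1\}$. By the case $i=2$, it is then zero. This contradicts \eqref{positive}. So the range of $P$ is spanned by one unit vector $\psi$, and $\langle f,\psi\rangle\neq0$.

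\medskip
\textsc{The derivatives of $\psi$.}
Choose $L_m\in\cK$ converging to $P$ in operator norm. The kernels
\[ (KL_mK)(y,x)=\langle L_mK(\cdot,x),K(\cdot,y)\rangle \]
lie in $\cK$ and converge in $L^\infty$ to $\lambda^2\psi(y)\overline{\psi(x)}$. So $\Delta_t\psi$ is $\cN$-measurable for almost every $t$. It follows that
\[ T^h\psi\,\overline{T^k\psi}=\E_t\big(T^h\psi\,\overline{T^t\psi}\big)\big(T^t\psi\,\overline{T^k\psi}\big) \]
is $\cN$-measurable for every $h,k\in Z$.

Countably many translates of the set $\{\psi\neq0\}$ cover almost all of $Z$, since a countable union of translates with the largest possible measure is translation-invariant. So we can choose $k_1,k_2,\ldots \in Z$ and define $\phi(x):=\sgn\psi(x+k_l)$, where $l=l(x)$ is least with $\psi(x+k_l)\neq0$. By the previous paragraph the functions $l$, $a:=\psi\overline\phi$ and $\Delta_h\phi$ (for every $h$) are all $\cN$-measurable.

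A translation of $Z^{s+2}$ shifts each vertex of the cube by a constant. So Lemma \ref{dich} applies to $\partial^{s+1}\phi$ and $\cN^{[s+1]}$. By \eqref{positive} we have $\E\,\partial^{s+1}a\,\partial^{s+1}\phi>0$, and so $\partial^{s+1}\phi$ is $\cN^{[s+1]}$-measurable. Thus $\phi$ is a character and $\psi=a\phi$. This proves Proposition \ref{exist}.

\section{Ruling out torsion}\label{torsion-sec}

Here we prove Proposition \ref{torsion}. Consider functions of $x,y,h_1,\dots,h_m\in Z$, and let $\cL_m$ be the $\sigma$-algebra generated by those which omit at least one of the variables $h_i$.

\begin{lemma}\label{lower}
If $m\geq1$ and $a$ is $\cN_{m-1}$-measurable, then $a(x+h_1+\dots+h_m)$ is $\cL_m$-measurable.
\end{lemma}

\begin{proof}
For $m=1$, the function $a$ is constant. For $m\geq2$ we may assume that $a$ is a character of order $m-1$. Its value at the top vertex $x+h_1+\dots+h_m$ is determined by $\partial^ma$ and by its values at the other vertices, each of which omits a variable. Moreover $\partial^ma$ is $\cN_{m-2}^{[m]}$-measurable. Finally $\cN_{m-2}^{[m]}\subseteq\cL_m$: only the top vertex needs checking, and for this we use the case $m-1$ with $x+h_m$ in place of $x$.
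\end{proof}

Consequently, if $a$ is $\cN$-measurable and $c_1,\dots,c_s$ are integers, then $a(x+\sum_ic_ih_i)$ and $a(y+\sum_ic_ih_i)$ are $\cL_s$-measurable. This is trivial if some $c_i$ vanishes, and otherwise follows by rescaling the $h_i$.

Let $\phi$ and $q$ be as in Proposition \ref{torsion}. By telescoping,
\begin{align*}
\partial^s\phi(x;qh_1,h_2,\dots,h_s)&=\prod_{l=0}^{q-1}\partial^s\phi(x+lh_1;h)\\
&=\partial^s(\phi^q)(y;h)\prod_{l=0}^{q-1}\partial^{s+1}\phi(x+lh_1;h,y-x-lh_1).
\end{align*}
Every factor in the last line is $\cL_s$-measurable, by the preceding remark. Hence so is $\phi(x+qh_1+h_2+\dots+h_s)$. If $\|\phi\|_{U^s}$ were zero, this function would be orthogonal to $L^2(\cL_s)$, by \eqref{cs} for each fixed $y$ and a rescaling of $h_1$. So $\|\phi\|_{U^s}>0$. By \eqref{ind} and Lemma \ref{dich}, $\phi$ is $\cN$-measurable, as required.

\section{Correcting a cocycle}\label{correct-sec}

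In this section we prove Proposition \ref{correct}. We first improve the $L^1$ approximation to a uniform one, and then take logarithms and average. Implied constants depend only on $d$. Let $\pi\colon Z\to X$ generate $\cB$, and put $\rho:=\E(\sigma|\cB^{[d]})$. The variables $h,k$ range over $Z^d$, and we regard $(x;h,k)$ as a cube of dimension $2d$.

\medskip
\textsc{Step 1: an approximation at almost every root.}
Using \eqref{cocycle} to replace the $h_i$ by the $k_i$ one at a time, we get
\[ \sigma(x;h)\overline{\sigma(x;k)}=\prod_{i=1}^d\sigma(c_i),\qquad c_i:=(x+k_i;k_1,\dots,k_{i-1},h_i-k_i,h_{i+1},\dots,h_d). \]
For each fixed $x$, the cube $c_i$ is uniformly distributed in $Z^{1+d}$. So $R:=\prod_i\rho(c_i)$ satisfies
\begin{equation}\label{two-cubes}
\E_{h,k}\big|\sigma(x;h)\overline{\sigma(x;k)}-R(x;h,k)\big|\leq d\eps\quad\text{for almost every }x.
\end{equation}
The vertices of $c_i$ are vertices of $(x;h,k)$, so $R$ is $\cB^{[2d]}$-measurable. Replace $R$ by $\E(R|\cA_I\vee\cA_J)$, where $I$ indexes $h$ and $J$ indexes $k$. This preserves \eqref{two-cubes}, since both $x$ and $\sigma(x;h)\overline{\sigma(x;k)}$ are measurable for $\cA_I\vee\cA_J$. By regularity, $R$ is now a Borel function of $\pi[x;h]$ and $\pi[x;k]$, bounded by $1$.

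Choose a dense sequence in the unit ball of $C(\HK^d(X))$, and compose it with $\pi[x;h]$ to get functions $\rho_1,\rho_2,\dots$ on $Z^{1+d}$. For almost every $x$, fixing a suitable $k$ in \eqref{two-cubes} shows that $\sigma(x;\cdot)$ is within $d\eps$ in $L^1$ of a Borel function of $\pi[x;\cdot]$ bounded by $1$. It is therefore within $2d\eps$ of some $\rho_l(x;\cdot)$, and for this $l$ we have
\begin{equation}\label{select}
\E_{h,k}\big|R(x;h,k)-\rho_l(x;h)\overline{\rho_l(x;k)}\big|\leq5d\eps.
\end{equation}
Let $l(x)$ be the least index satisfying \eqref{select}. The left side of \eqref{select} is a $\cB$-measurable function of $x$, because $\cB$ is closed. Hence $\rho_*(x;h):=\rho_{l(x)}(x;h)$ is $\cB^{[d]}$-measurable.

Put $b(x):=\E_h\,\sigma\overline{\rho_*}(x;h)$ and $v:=\sgn b$. Both are $\cD$-measurable. By \eqref{two-cubes} and \eqref{select} we have $1\geq|b|^2\geq1-6d\eps$, and so
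\begin{equation}\label{rooted}
\E_h|\sigma(x;h)-v(x)\rho_*(x;h)|^2\leq2-2|b(x)|=O(\eps)\quad\text{for almost every }x.
\end{equation}

We may also arrange that $\|v-1\|_1=O(\eps)$. Indeed, $b':=\E_h\,\rho\overline{\rho_*}$ is $\cB$-measurable and $\|b-b'\|_1\leq\eps$, so $\|v-\sgn b'\|_1=O(\eps)$ by \eqref{sgn}. Divide $v$ by $\sgn b'$, and multiply $\rho_*$ by $\sgn b'(x)$. This leaves $v\rho_*$ unchanged, and preserves the measurability of both factors.

\medskip
\textsc{Step 2: a uniform approximation.}
Write $c:=(x;h)$ and
\[ c^\omega:=(x+\omega\cdot h;\,k_1-\omega_1h_1,\dots,k_d-\omega_dh_d). \]
The vertices of $c^\omega$ are vertices of $(x;h,k)$. For fixed $c$ and random $k$, the cube $c^\omega$ is uniformly distributed among the cubes with root $x+\omega\cdot h$. One application of \eqref{cocycle} in each direction, with the roles of $h_i$ and $k_i$ exchanged, shows that every cocycle satisfies
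\begin{equation}\label{grid}
\sigma(c)=\prod_\omega\cC^{|\omega|}\sigma(c^\omega).
\end{equation}
Apply \eqref{rooted} to each factor and average over $k$. We find that the cocycle $\sigma':=\sigma\,\overline{\partial^dv}$ satisfies
\[ \Big|\sigma'(c)-\E_k\prod_\omega\cC^{|\omega|}\rho_*(c^\omega)\Big|=O(\sqrt\eps)\quad\text{for almost every }c. \]
The average here is $\cB^{[d]}$-measurable, by regularity. Let $\rho'$ be its sign. By \eqref{sgn} we can write $\sigma'=\rho'e(\tau)$, where $\tau$ is real and $\cD^{[d]}$-measurable, and $\|\tau\|_\infty=O(\sqrt\eps)$.

\medskip
\textsc{Step 3: averaging the logarithm.}
Put
\[ \theta(x;h,k):=\tau(c)-\sum_\omega(-1)^{|\omega|}\tau(c^\omega). \]
By \eqref{grid} for $\sigma'$, the function $e(\theta)$ is a product of values of $\rho'$ and their conjugates, so it is $\cB^{[2d]}$-measurable. For small $\eps$ we have $|\theta|<1/2$, so $\theta$ itself is $\cB^{[2d]}$-measurable. Let $w(x):=\E_h\tau(x;h)$, which is $\cD$-measurable and of size $O(\sqrt\eps)$. Then
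\[ \E_k\theta(x;h,k)=\tau(c)-\sum_\omega(-1)^{|\omega|}w(x+\omega\cdot h), \]
and this function is $\cB^{[d]}$-measurable by regularity. With $u:=v\,e(w)$ we have $\sigma\,\overline{\partial^du}=\rho'e(\E_k\theta)$. This proves Proposition \ref{correct}.

\section{Building a nilmanifold}\label{build}

We turn to Proposition \ref{extend}. This section constructs the new nilfactor, and the next shows that it is good. Let $\pi\colon Z\to X=G/\Gamma$ generate $\cB$, and put $d:=s+1$. By hypothesis,
\[ \partial^d\phi(x;h)=\rho(\pi[x;h]) \]
for some Borel map $\rho\colon\HK^d(X)\to\T^r$. By balance, a Borel identity holds $\mu_m$-almost everywhere exactly when it holds at $\pi[x;h]$ for almost every $(x;h)$. We pass freely between the two.

Let $\cG$ be the set of pairs $(t,u)$, where $t\in G$ and $u\colon X\to\T^r$ is a Borel map defined up to $\mu_0$-null sets. With the product
\[ (t,u)(t',u'):=(tt',(u\circ t')u') \]
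and the topology of $G\times L^1$, this is a Hausdorff topological group. The pairs $(\id,z)$ with $z$ constant form a central copy of $\T^r$. Let $\cQ$ be the set of tuples $(t_\omega,u_\omega)_\omega\in\cG^{\{0,1\}^d}$ such that $(t_\omega)_\omega\in\HK^d(G)$ and
\begin{equation}\label{preserve}
\rho\big((t_\omega c_\omega)_\omega\big)=\rho(c)\prod_\omega\cC^{|\omega|}u_\omega(c_\omega)\quad\text{for $\mu_d$-almost every }c.
\end{equation}
Since $\HK^d(G)$ preserves $\mu_d$, the set $\cQ$ is a group.

\begin{lemma}[Small translations lift]\label{small}
Let $0\leq i\leq s$. For each $t\in G_i$ close to the identity there is a map $u$ such that $(t,u)^E\in\cQ$ for every face $E$ of codimension $i$. One can choose $u$ so that $u\to1$ in $L^1$ as $t\to\id$.
\end{lemma}

\begin{proof}
A symmetry of $\{0,1\}^d$ preserves $\mu_d$. It preserves or conjugates $\rho$, according as it preserves or reverses the parity of $|\omega|$. So it suffices to treat the face $E=\{\omega_1=\dots=\omega_i=1\}$. Put
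\[ \sigma(x;h):=\rho(t^E\pi[x;h])\,\overline{\rho(\pi[x;h])}. \]
Translation is continuous on $L^1(\mu_d)$, so $\sigma\to1$ in $L^1$ as $t\to\id$.

Consider \eqref{cocycle} for $\partial^d\phi$ in a direction $l$. The three cubes in it have their vertices in the $(d+1)$-cube $(x;h,k)$, so it is an identity for $\rho$ at $\mu_{d+1}$-almost every point. It therefore remains true if we first apply $t$ on the face $\{\omega_1=\dots=\omega_i=1\}$ of the $(d+1)$-cube. If $l>i$, this applies $t^E$ to all three cubes, and so $\sigma$ satisfies \eqref{cocycle} in direction $l$. If $l\leq i$, it applies $t^E$ to the first and third cubes and fixes the second. In that case
\[ \sigma(x;h)=\sigma(x+k;h^{l\to h_l-k}). \]
It follows that
\[ \sigma(x;h)=\sigma'(x+h_1+\dots+h_i;\,h_{i+1},\dots,h_d), \]
where each coordinate of $\sigma'$ is a $(d-i)$-cocycle. After we reflect the cube in the first $i$ directions, $\sigma'$ becomes the average of $\sigma$ over $h_1,\dots,h_i$. So $\sigma'$ is $\cB^{[d-i]}$-measurable, by regularity.

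Apply Proposition \ref{correct} to each coordinate of $\sigma'$, with the trivial nilfactor and with $\cD=\cB$. This gives $\sigma'=\partial^{d-i}(u'\circ\pi)$, where $u'\to1$ in $L^1$. Take $u:=\cC^iu'$.
\end{proof}

\begin{lemma}[The group]\label{group}
There are a connected, simply connected nilpotent Lie group $\tilde G$ and a continuous homomorphism $a\mapsto(t_a,u_a)$ from $\tilde G$ to $\cG$ with the following properties.
\begin{itemize}
\item[(i)] The map $a\mapsto t_a$ is onto $G$. Its kernel is a central copy of $\R^r$, and $u_z=e(z)$ for $z\in\R^r$.
\item[(ii)] The preimages $\tilde G_i$ of $G_i$ for $i\leq s$, with $\tilde G_{s+1}:=\{\id\}$, form a filtration.
\item[(iii)] The image of $\HK^d(\tilde G)$ lies in $\cQ$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H \leq \cG$ consist of the elements whose constant tuple lies in $\cQ$. By Lemma \ref{small} with $i=0$, the projection $H\to G$ is open, and hence onto. Its kernel consists of the pairs $(\id,u)$ with $\partial^d(u\circ\pi)=1$. By Lemma \ref{phase}, $\T^r$ is open in this kernel. So $H/\T^r\to G$ is a covering map. Since $G$ is simply connected, the identity component of $H/\T^r$ is isomorphic to $G$. Its preimage in $H$ is a central extension of $G$ by $\T^r$, and so is a connected nilpotent Lie group by Theorem \ref{gleason}. Let $\tilde G$ be the universal cover of this group. Then (i) holds.

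Let $i\leq s$, and let $E$ have codimension $i$. We claim that $a^E$ maps into $\cQ$ for every $a\in\tilde G_i$. As $\tilde G_i$ is connected, we may assume that $a$ is close to the identity. Let $(t_a,u)$ be given by Lemma \ref{small}. It lies in $H$, because $\{0,1\}^d$ is a disjoint union of faces of codimension $i$. So $(\id,u_a\overline u)$ is an element of $H$ close to the identity, which forces $u_a\overline u$ to be constant. A constant on $E$ cancels in \eqref{preserve}, since $E$ has positive dimension. The claim follows, and it gives (iii) once we have (ii).

For (ii), the inclusion $[\tilde G_i,\tilde G_l]\subseteq\tilde G_{i+l}$ is clear when $i+l\leq s$. It remains to show that $a\in\tilde G_i$ and $b\in\tilde G_l$ commute when $i,l\geq1$ and $i+l=s+1$. Their commutator $z$ lies in $\R^r$. Choose faces $E,E'$ of codimensions $i,l$ which meet in a single vertex. Then $[a^E,b^{E'}]=z^{E\cap E'}$ maps into $\cQ$, and \eqref{preserve} gives $e(z)=1$. So the commutator map from the connected space $\tilde G_i\times\tilde G_l$ takes values in $\Z^r$, and is therefore trivial.
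\end{proof}

The group $\tilde G$ acts transitively on $X$. Let $\Lambda$ be the stabiliser of the base point $o:=\Gamma$, so that $\Lambda/\R^r=\Gamma$. The next lemma is Mackey's description \cite{mackey} of a cocycle over a transitive action, and we include the proof.

\begin{lemma}[The vertical coordinate]\label{vertical}
There are a continuous homomorphism $\chi\colon\Lambda\to\T^r$, equal to $e$ on $\R^r$, and a Borel map $\Phi\colon\tilde G\to\T^r$ such that
\begin{align}
\Phi(b\lambda)&=\Phi(b)\chi(\lambda)&&\text{for all }b\in\tilde G\text{ and }\lambda\in\Lambda,\label{right}\\
\Phi(ab)&=u_a(bo)\Phi(b)&&\text{for every }a\in\tilde G\text{ and almost every }b.\label{left}
\end{align}
\end{lemma}

\begin{proof}
Since $a\mapsto u_a$ is continuous into $L^1(X)$, we may take $u_a(y)$ to be jointly Borel. By Fubini's theorem there is a point $y=b_0o$ such that $u_{ab}(y)=u_a(by)u_b(y)$ for almost every $(a,b)$. Put $\Phi(b):=u_{bb_0^{-1}}(y)$. Then \eqref{left} holds for almost every $a$. It holds for every $a$, because both sides depend continuously on $a$ in $L^1_{\mathrm{loc}}(\tilde G)$.

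For $\lambda\in\Lambda$, the function $\Phi(b\lambda)\overline{\Phi(b)}$ is left-invariant by \eqref{left}. So it is almost everywhere equal to a constant $\chi(\lambda)$, and $\chi$ is a homomorphism. By \eqref{left} again, $\chi=e$ on the open subgroup $\R^r$ of $\Lambda$, so $\chi$ is continuous. Finally, a Borel section of $\tilde G\to X$ identifies $\tilde G$ with $X\times\Lambda$. In these coordinates $\Phi\overline\chi$ is almost everywhere a function on $X$, by Fubini's theorem. So a change on a null set makes \eqref{right} hold everywhere.
\end{proof}

Put $\tilde\Gamma:=\ker\chi$. Then $\tilde\Gamma\cap\R^r=\Z^r$ and $\Lambda=\R^r\tilde\Gamma$. So for $i\leq s$ the group $\tilde\Gamma\cap\tilde G_i$ is an extension of $\Gamma\cap G_i$ by $\Z^r$, and is a lattice in $\tilde G_i$. Thus $\tilde X:=\tilde G/\tilde\Gamma$ is a filtered nilmanifold of degree $\leq s$. By \eqref{right}, $\Phi$ is a function on $\tilde X$. Together with the projection to $X$ it gives a Borel isomorphism
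\begin{equation}\label{iso}
\tilde X\cong X\times\T^r,
\end{equation}
in which $z\in\R^r$ acts by multiplying the second coordinate by $e(z)$.

Let $V_m \leq \HK^m(\tilde G)$ be generated by the $z^E$ with $z\in\R^r$ and $E$ of codimension at most $s$.

\begin{lemma}[Cubes]\label{fibres}
The map $\HK^m(\tilde X)\to\HK^m(X)$ is onto, and its fibres are the orbits of $V_m$. Moreover, there is $\kappa\in\T^r$ such that, for $\mu_d$-almost every $c$ and every $\tilde c \in \HK^d(\tilde X)$ above $c$,
\begin{equation}\label{primitive}
\prod_\omega\cC^{|\omega|}\Phi(\tilde c_\omega)=\kappa\,\rho(c).
\end{equation}
\end{lemma}

\begin{proof}
The generators of $\HK^m(G)$ lift to $\HK^m(\tilde G)$, which gives surjectivity. Suppose that $b,b'\in\HK^m(\tilde G)$ have the same image in $\HK^m(X)$. Then $b^{-1}b'$ has entries in $\Lambda$. By (N2) it is a product of elements $\lambda_\alpha^{E_\alpha}$ with $|\alpha|\leq s$ and $\lambda_\alpha\in\R^r\tilde\Gamma$. So the images of $b$ and $b'$ in $\HK^m(\tilde X)$ lie in one orbit of $V_m$.

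The left side of \eqref{primitive} is $V_d$-invariant, because faces of codimension at most $s$ have positive dimension. It is therefore a Borel function $\rho'$ of $c$. By \eqref{right} and \eqref{left}, $\rho'$ satisfies \eqref{preserve} for every tuple in the image of $\HK^d(\tilde G)$. So does $\rho$, by Lemma \ref{group}(iii). Hence $\rho'\overline\rho$ is invariant, up to null sets, under the transitive action of $\HK^d(G)$. It is therefore constant almost everywhere.
\end{proof}

\begin{lemma}[The orbit]\label{orbit}
There is a nilfactor $\tilde\pi\colon Z\to\tilde X$ which, in the coordinates \eqref{iso}, equals $(\pi,\phi)$ almost everywhere.
\end{lemma}

\begin{proof}
Let $g_j$ be the sequences defining $\pi$. Lift their coefficients to obtain $\tilde g_j\in P^0(\tilde G)$. We first make these lifts periodic modulo $\tilde\Gamma$. The sequence $\lambda_j(n):=\tilde g_j(n)^{-1}\tilde g_j(n+p_j)$ lies in $P^1(\tilde G)$ and maps $\Z$ into $\Lambda$. By (N1), differencing it $s$ times gives the identity. Hence $\chi(\lambda_j(n))=e(q_j(n))$ for some $\R^r$-valued polynomial $q_j$ of degree at most $s-1$. Choose a polynomial $R_j$ of degree at most $s$ with
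\[ R_j(n+p_j)-R_j(n)=-q_j(n). \]
Since $\R^r\subseteq\tilde G_s$, we have $R_j\in P^0(\tilde G)$. After we multiply $\tilde g_j$ by $R_j$, the orbit $\tilde g_j(n)\tilde\Gamma$ has period $p_j$. These orbits define a nilfactor $\tilde\pi$ lying above $\pi$.

Every cube $\tilde\pi[x;h]$ lies in $\HK^d(\tilde X)$, and its projection $\pi[x;h]$ has distribution $\mu_d$. So \eqref{primitive} shows that $\partial^d(\phi\cdot\overline{\Phi\circ\tilde\pi})$ is constant. Being a cocycle, it equals $1$. By Lemma \ref{phase},
\[ \phi(x)\overline{\Phi(\tilde\pi(x))}=\lim_je(R_j'(x_j)) \]
for some $\R^r$-valued polynomials $R_j'$ of degree at most $s$ such that $e(R_j')$ has period $p_j$ on $\Z$. Multiplying $\tilde g_j$ by $R_j'$ finishes the proof.
\end{proof}

Thus the $\sigma$-algebra $\tilde\cB$ generated by $\cB$ and $\phi$ is a nilfactor of degree $\leq s$.

\section{The equidistribution argument}\label{equi}

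It remains to show that $\tilde\cB$ is good. This is where we use the independence of $\phi$. Fix $m$. For $\alpha\subseteq[m]$ define $z_\alpha\colon Z^{1+m}\to\T^r$ by
\[ z_\alpha(x;h):=\partial^{|\alpha|}\phi(x;h_\alpha)=\prod_{\omega\subseteq\alpha}\cC^{|\omega|}\phi(x+\omega\cdot h). \]
The $z_\alpha$ determine the values of $\phi$ at all the vertices. Those with $|\alpha|>s$ are products of values of $\partial^{s+1}\phi$ and its conjugate on faces, so they are $\cB^{[m]}$-measurable. Hence $\tilde\cB^{[m]}$ is generated by $\cB^{[m]}$ and the \emph{monomials}
\[ M=\prod_{|\alpha|\leq s}z_\alpha^{\xi_\alpha},\qquad\xi_\alpha\in\Z^r. \]

\begin{lemma}[Orthogonality]\label{orth}
Let $\mathcal I$ be a family, possibly empty, of subsets of $[m]$. Suppose that some $\alpha$ with $\xi_\alpha\neq0$ is contained in no member of $\mathcal I$. Then
\[ \E\Big(M\,\Big|\,\cB^{[m]}\vee\bigvee_{I\in\mathcal I}\cA_I\Big)=0. \]
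\end{lemma}

\begin{proof}
It suffices to show that
\[ \E\,M\prod_\omega b_\omega(x+\omega\cdot h)\prod_{I\in\mathcal I}W_I(x;h_I)=0 \]
for bounded $W_I$ and bounded $\cB$-measurable $b_\omega$. By adding unused variables we may assume that $m\geq s$. Take a maximal $\alpha$ with the stated property, and a set $\beta$ of size $s$ with $\alpha\subseteq\beta\subseteq[m]$. Fix the $h_i$ with $i\notin\beta$, and view the integrand as a function of the $s$-cube $(x;h_\beta)$. A function of the vertex $\omega$ becomes a function of the vertex $\omega\cap\beta$.

By maximality, the only factor of $M$ that involves a vertex containing $\alpha$ is $z_\alpha^{\xi_\alpha}$. So the function at the vertex $\alpha$ is $a\phi^{\pm\xi_\alpha}$, where $a\in L^\infty(\cN)$ is a product of translates of the $b_\omega$. By independence and Lemma \ref{dich}, this function has conditional expectation zero on $\cN$. By \eqref{ind} its $U^s$-norm is zero.

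Every other vertex lies in one of the faces $\{\omega_i\neq\alpha_i\}$, $i \in \beta$. Each $W_I$ also depends only on such a face, as we see by taking $i\in\alpha\setminus I$. Now apply \eqref{cs}.
\end{proof}

\textsc{Regularity.}
By linearity and density it is enough to consider functions $WM$, where $W$ is bounded and $\cB^{[m]}$-measurable and $M$ is a monomial. If some $\alpha$ with $\xi_\alpha\neq0$ is contained in neither $I$ nor $J$, then $\E(WM|\cA_I\vee\cA_J)=0$ by Lemma \ref{orth}. Otherwise $M$ is $\tilde\cB^I\vee\tilde\cB^J$-measurable. Then so is
\[ \E(WM|\cA_I\vee\cA_J)=M\,\E(W|\cA_I\vee\cA_J), \]
by the regularity of $\cB$.

\medskip
\textsc{Balance.}
By Lemma \ref{orbit}, we may use $\pi[x;h]$ and the $z_\alpha$ as coordinates for $\tilde\pi[x;h]$. Lemma \ref{orth} with $\mathcal I=\emptyset$ says that $(z_\alpha)_{|\alpha|\leq s}$ is uniformly distributed and independent of $\cB^{[m]}$, and hence of the remaining coordinates. An element of $V_m$ multiplies these $z_\alpha$ by constants and fixes the remaining coordinates. So the distribution of $\tilde\pi[x;h]$ is $V_m$-invariant, and it projects to $\mu_m$.

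The invariant probability measure on $\HK^m(\tilde X)$ has the same two properties. They determine the measure, because $V_m$ acts through a compact torus and is transitive on each fibre (Lemma \ref{fibres}). So $\tilde\cB$ is balanced.

This completes the proof of Proposition \ref{extend}, and with it the proofs of Theorems \ref{structure} and \ref{main}.

\appendix

\section{Polynomial phases}\label{phase-app}

Lemma \ref{phase} is a limit form of the nearly extremal case of the inverse theorem, for which see \cite{akklr,et}. On $Z$ it has a quick direct proof.

\begin{proof}[Proof of Lemma \ref{phase}]
Weyl differencing shows that $\E\,\mathbf e(Q)=0$ for every nonconstant $Q\in Z[x]$. So the second assertion follows from the first, which we prove by induction on $d$. Write $\phi=\lim_j\phi_j$ with $|\phi_j|=1$. The case $d=0$ is trivial. If $d=1$, then $\lim_j \|\phi_j\|_{U^2}=1$, so the largest Fourier coefficient of $\phi_j$ tends to $1$ in modulus, and the claim follows.

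Let $d\geq2$. By induction, for almost every $h$ we have $\Delta_h\phi=\kappa_h\mathbf e(Q_h)$ with $\deg Q_h\leq d-1$ and $Q_h(0)=0$. Every element of $Z$ is a sum of two such $h$, and
\begin{equation}\label{sum}
\Delta_{h+k}\phi=T^k\Delta_h\phi\cdot\Delta_k\phi.
\end{equation}
So such a representation exists for every $h$. It is unique by the first sentence of the proof. Let $a(h)$ be the coefficient of $x^{d-1}$ in $Q_h$. By \eqref{sum}, the map $a\colon Z\to Z$ is additive.

For $h\in\Z/p_j\Z$, consider the polynomials over $\Z/p_j\Z$ of degree at most $d-1$ without constant term. Choose one whose phase has the largest correlation with $\Delta_h\phi_j$, and let $a_j(h)$ be its coefficient of $x^{d-1}$. Since distinct such phases on $Z$ are orthogonal, $a(h)=(a_j(h_j))$ for all $h\in Z$. Hence $a_j$ is additive for most $j$, and so $a(h)=a(1)h$.

Put $\phi'(x):=\phi(x)\mathbf e(-a(1)x^d/d)$. Each $\Delta_h\phi'$ is a polynomial phase of degree at most $d-2$. So $\partial^d\phi'=1$, and the inductive hypothesis applies to $\phi'$.
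\end{proof}

\section{From polynomial orbits to linear ones}\label{lift-app}

The following reduction is known; see \cite{leibman} and \cite[Appendix C]{gtz}. We follow the construction in the latter, using $P^1$ in place of $P^0$ to keep the step at most $s$.

\begin{proposition}\label{lift}
Let $s\geq1$, let $G/\Gamma$ be a filtered nilmanifold of degree $\leq s$, let $F\colon G/\Gamma\to\C$ be continuous with $|F|\leq1$, and let $c>0$. There are an $s$-step nilmanifold $G'/\Gamma'$ and a smooth function $F'$ on it, with $|F'|\leq1$, such that the following holds. For every $g\in P^0(G)$ there are $a\in G'$ and $y\in G'/\Gamma'$ with
\[ |F(g(n)\Gamma)-F'(a^ny)|\leq c\qquad\text{for all }n\in\Z. \]
\end{proposition}

\begin{proof}
Let $\R=\{T^h\}$ act on $P^0$ by shifts, so that $T^hgT^{-h}=g(\cdot+h)$ in $P^0\rtimes\R$. Put $G':=P^1\rtimes\R$ and $\Gamma':=P^1(\Gamma)\rtimes\Z$. By (N1), $G'$ is connected and simply connected, and $\Gamma'$ is a lattice. Differentiation maps $\log P^k$ into $\log P^{k+1}$, and so does the bracket with any element of $\log P^1$. Since $P^{s+1}$ is trivial, $G'$ is nilpotent of step at most $s$.

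The image of $P^1$ in $G'/\Gamma'$ is a compact copy of $P^1/P^1(\Gamma)$. On it we have the continuous function $b\Gamma'\mapsto F(b(0)\Gamma)$, $b \in P^1$. Extend this function continuously to $G'/\Gamma'$, keeping the bound $1$. Let $F'$ be a smooth function, bounded by $1$, which is uniformly within $c$ of the extension.

Given $g\in P^0$, put $g_*:=g\,g(0)^{-1}$, so that $g_*(0)=\id$. Set
\[ a:=g_*^{-1}T^1g_*=g_*^{-1}g_*(\cdot+1)\,T^1\qquad\text{and}\qquad y:=g(0)\Gamma', \]
where $g(0)$ is viewed as a constant element of $P^1$. Then $a\in G'$ by (N1). We have $a^ny=b\Gamma'$, where $b=g_*^{-1}g_*(\cdot+n)g(0)\in P^1$. Since $b(0)=g(n)$, the proposition follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{akklr} N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn and D. Ron, \emph{Testing low-degree polynomials over $GF(2)$}, RANDOM--APPROX 2003, 188--199.

\bibitem{acs} O. Antol\'{\i}n Camarena and B. Szegedy, \emph{Nilspaces, nilmanifolds and their morphisms}, arXiv:1009.3825.

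\bibitem{candela} P. Candela, \emph{Notes on nilspaces: algebraic aspects}, arXiv:1601.03693, and \emph{Notes on compact nilspaces}, arXiv:1605.08940.

\bibitem{cgs-spectral} P. Candela, D. Gonz\'alez-S\'anchez and B. Szegedy, \emph{Spectral algorithms in higher-order Fourier analysis}, arXiv:2501.12287.

\bibitem{cgs-jt} P. Candela, D. Gonz\'alez-S\'anchez and B. Szegedy, \emph{A proof of the Jamneshan--Tao conjecture by embedding nilspaces in nilmanifolds}, arXiv:2611.17567.

\bibitem{cs-inverse} P. Candela and B. Szegedy, \emph{Regularity and inverse theorems for uniformity norms on compact abelian groups and nilmanifolds}, J. Reine Angew. Math. \textbf{789} (2022), 1--42.

\bibitem{cs-couplings} P. Candela and B. Szegedy, \emph{Nilspace factors for general uniformity seminorms, cubic exchangeability and limits}, Mem. Amer. Math. Soc. \textbf{287} (2023), no. 1425.

\bibitem{et} T. Eisner and T. Tao, \emph{Large values of the Gowers--Host--Kra seminorms}, J. Anal. Math. \textbf{117} (2012), 133--186.

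\bibitem{es} G. Elek and B. Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, Adv. Math. \textbf{231} (2012), 1731--1772.

\bibitem{gleason} A. M. Gleason, \emph{The structure of locally compact groups}, Duke Math. J. \textbf{18} (1951), 85--104.

\bibitem{gowers} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem{gt-u3} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. \textbf{51} (2008), 73--153.

\bibitem{gt-primes} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{gt-orbits} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{gtz-u4} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^4$-norm}, Glasg. Math. J. \textbf{53} (2011), 1--50.

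\bibitem{gtz} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem{gmv} Y. Gutman, F. Manners and P. Varj\'u, \emph{The structure theory of nilspaces II, III}, arXiv:1605.08948, arXiv:1605.08950.

\bibitem{hk} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. \textbf{161} (2005), 397--488.

\bibitem{hk-book} B. Host and B. Kra, \emph{Nilpotent structures in ergodic theory}, Math. Surveys Monogr. \textbf{236}, Amer. Math. Soc., 2018.

\bibitem{leibman} A. Leibman, \emph{Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold}, Ergodic Theory Dynam. Systems \textbf{25} (2005), 201--213.

\bibitem{lss} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

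\bibitem{mackey} G. W. Mackey, \emph{Imprimitivity for representations of locally compact groups I}, Proc. Nat. Acad. Sci. U.S.A. \textbf{35} (1949), 537--545.

\bibitem{malcev} A. I. Mal'cev, \emph{On a class of homogeneous spaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{13} (1949), 9--32.

\bibitem{manners} F. Manners, \emph{Quantitative bounds in the inverse theorem for the Gowers $U^{s+1}$-norms over cyclic groups}, arXiv:1811.00718.

\bibitem{sz-alg} B. Szegedy, \emph{Higher order Fourier analysis as an algebraic theory I, II, III}, arXiv:0903.0897, arXiv:0911.1157, arXiv:1001.4282.

\bibitem{sz-hofa} B. Szegedy, \emph{On higher order Fourier analysis}, arXiv:1203.2260.

\bibitem{tao} T. Tao, \emph{Hilbert's fifth problem and related topics}, Grad. Stud. Math. \textbf{153}, Amer. Math. Soc., 2014.

\bibitem{ziegler} T. Ziegler, \emph{Universal characteristic factors and Furstenberg averages}, J. Amer. Math. Soc. \textbf{20} (2007), 53--97.

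\end{thebibliography}

\end{document}
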